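\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{againPower}{Theorem~\ref{Thm:Power}}
\newtheorem*{againKirby}{Theorem~\ref{Thm:Kirby}}
\newtheorem*{againShorten}{Theorem~\ref{Thm:Shorten}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{case}{Case}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bdy}{\partial}

\begin{document}

\title{Satellite knots with large winding number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a satellite knot has strictly larger crossing number than its companion once its winding number exceeds a universal constant.
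This answers Problem~1.67 of Kirby's list for all but finitely many winding numbers.
More precisely, the ratio of the two crossing numbers is at least a fixed multiple of a fixed positive power of the winding number.
Both statements are deduced from a shortening theorem.
Suppose that a knot $K$ winds sufficiently many times around a knotted solid torus.
Then this solid torus contains a second knot, with at most half the crossing number of $K$, whose winding number per crossing is at least a definite fraction of that of $K$.
\end{abstract}

\maketitle

\section{Introduction}
\label{Sec:Intro}

The crossing number $c(K)$ of a knot $K$ is easy to bound from above, by drawing a diagram.
Lower bounds are scarce, and even the effect of the basic operations of knot theory is not understood.
Problem~1.67 of Kirby's list~\cite{Kirby} asks whether a satellite knot always has larger crossing number than its companion.
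Much more is expected.
If $K$ winds $w$ times around its companion $J$, then the obvious diagram of $K$ has at least $w^2 c(J)$ crossings.
It is conjectured that no diagram has fewer; see~\cite{FreedmanHe, HTW}.

The best general result known to us is Lackenby's inequality $c(K) \geq c(J)/10^{13}$, proved in~\cite{Lackenby:Satellite}.
This does not improve as $w$ grows.
Here we give a bound that does.

\begin{theorem}
\label{Thm:Power}
Suppose that $K$ is a satellite knot with companion $J$ and winding number $w$.
Then
\[
c(K) \geq \frac{w^{a}}{2 \cdot 10^{13}} \, c(J), \qquad \text{where } a = 10^{-17}.
\]
\end{theorem}

Thus the ratio $c(K)/c(J)$ tends to infinity with $w$, uniformly over all companions and all patterns.
In particular, Kirby's question has a positive answer for all but finitely many winding numbers.

\begin{theorem}
\label{Thm:Kirby}
There is a universal constant $w_0$ with the following property.
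Suppose that $K$ is a satellite knot with companion $J$ and winding number at least $w_0$.
Then $c(K) > c(J)$.
\end{theorem}

For example, every cable on at least $w_0$ strands, of every non-trivial knot, has larger crossing number than that knot.

An important precursor is the work of Freedman and He~\cite{FreedmanHe}, which gives $c(K) \geq w^2(2g(J) - 1)$, where $g$ denotes genus.
This has the expected dependence on $w$, but genus gives no upper bound on crossing number.
For twist knots, for instance, it yields $c(K) > c(J)$ only when $w^2 > c(J)$.
The content of Theorem~\ref{Thm:Kirby} is that $w_0$ does not depend on $J$.

There is a natural way to attack these theorems.
Let $V$ be the solid torus about $J$ that contains $K$.
One would like to take a subarc of $K$ that runs once around $V$, close it up inside $V$, and apply Lackenby's inequality to the result.
A typical such subarc meets only a small fraction of the crossings.
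However, we have no control over the position of $V$ relative to a minimal diagram of $K$.
Strands that are adjacent in the diagram may be far apart in $V$, and the closing arc may need more crossings than $K$ itself.

We therefore settle for a smaller gain, and then repeat.
Our main technical result is the following.
We set $W = 10^{2 \cdot 10^{16}}$.

\begin{theorem}
\label{Thm:Shorten}
Suppose that $V$ is a knotted solid torus in $S^3$.
Suppose that $K \subset V$ is a knot with winding number $w > W$.
Then there is a knot $K' \subset V$, with winding number $w' \geq 1$, such that
\[
c(K') \leq \frac{c(K)}{2}
\qquad \text{and} \qquad
\frac{w'}{c(K')} \geq \frac{1}{W} \cdot \frac{w}{c(K)}.
\]
\end{theorem}

The proof starts from the idea behind Lackenby and Schleimer's work on lens spaces~\cite{LackenbySchleimer}.
A normal torus may cut a tetrahedron into arbitrarily many pieces, but all except six of these lie in the \emph{parallelity bundle}.
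A curve that avoids this bundle can be given bounded complexity in each tetrahedron, however complicated the torus is.
They use this to find a core curve of a lens space in a bounded subdivision of any triangulation.

We apply the idea to the torus $\bdy V$, in a triangulation built from a minimal diagram of $K$.
A core curve is of no use to us, since it might visit every tetrahedron.
Instead we consider all of the curves that avoid the parallelity bundle.
They are carried by a graph $G$ whose size is linear in $c(K)$.
The bundle tells us which cycles of $G$ are null-homologous in $V$, by means of relations whose total length is again linear in $c(K)$.
Viewed at a scale proportional to $c(K)$, the graph and its relations become a linear system of bounded size.
Such a system can account for a large winding number only if some short cycle of $G$ already winds many times for its length.
That cycle, which need not follow $K$ anywhere, gives the knot $K'$.

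\subsection{Other work}

The count of non-parallel pieces goes back to Kneser~\cite{Kneser}.
Lackenby brought parallelity bundles to the study of crossing number in~\cite{Lackenby:Composite}.
The closest earlier work is~\cite{Lackenby:Satellite}, which combines them with the core curves of~\cite{Lackenby:CoreCurves}.
Sections~\ref{Sec:Diagrams} and~\ref{Sec:Normal} follow the approach of these papers and of~\cite{LackenbySchleimer}.
Section~\ref{Sec:Circuits} uses two familiar devices: replacing a space by a net, as in systolic geometry~\cite{Gromov}, and bounding solutions of linear systems by Hadamard's inequality, as in~\cite{HLP}.
To our knowledge the shortening theorem, and the resulting dependence on $w$, are new.

For special companions the coloured Jones polynomial gives far sharper results.
Kalfagianni and McConkey~\cite{KalfagianniMcConkey} prove the conjectured quadratic bound for cables of adequate knots.
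Kalfagianni and Lee~\cite{KalfagianniLee} find the crossing numbers of certain Whitehead doubles of adequate knots.
Our theorems make no assumption on the companion.

\subsection{Outline of paper}

We work in the PL category, and homology has integer coefficients.

In Section~\ref{Sec:Satellites}, we collect the facts about satellite knots that we need.
In Section~\ref{Sec:Diagrams}, we turn a diagram into a triangulation of $S^3$.
In Section~\ref{Sec:Normal}, we make the companion torus normal and describe the pieces of $V$.
In Section~\ref{Sec:Parallelity}, we build the graph $G$ and read off its relations from the parallelity bundle.
In Section~\ref{Sec:Circuits}, which is purely combinatorial, we find a short cycle with large winding number.
In Section~\ref{Sec:Proofs}, we prove the three theorems.

\subsection{The limits of the method}

We do not solve Kirby's problem in full.
For small winding numbers, including zero, we obtain nothing beyond Lackenby's inequality, which is the base case of our induction.
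The argument is homological, so it does not apply with the wrapping number in place of the winding number.
Also, our exponent is very far from the conjectured value of two.
We have not tried to optimise the constants.

\section{Satellite knots}
\label{Sec:Satellites}

\begin{definition}
A solid torus $V \subset S^3$ is \emph{knotted} if its core $J$ is a non-trivial knot.
Suppose that $K$ is a knot in the interior of $V$.
Its \emph{winding number} is the absolute value of $[K] \in H_1(V) \cong \ZZ$.
We call $K$ a \emph{satellite} with \emph{companion} $J$ if $K$ is not a core of $V$ and does not lie in a ball in $V$.
\end{definition}

The following is~\cite[Theorem~1.1]{Lackenby:Satellite}.

\begin{theorem}
\label{Thm:Lackenby}
Suppose that $K$ is a satellite knot with companion $J$.
Then $c(K) \geq c(J)/10^{13}$. \qed
\end{theorem}

For the rest of this section, $K$ has winding number $w \geq 1$ in a knotted solid torus $V$ with core $J$.
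Then $K$ does not lie in a ball in $V$.
So it is a satellite or a core, and in both cases the inequality of Theorem~\ref{Thm:Lackenby} holds.

Schubert~\cite{Schubert} showed that $g(K) \geq w \, g(J)$.
Seifert's algorithm gives $c(K) \geq 2g(K)$.
We deduce the following.

\begin{fact}
\label{Fac:Genus}
We have $c(K) \geq 2w$.
In particular, $K$ is non-trivial.
\end{fact}

Since $J$ is non-trivial, $\bdy V$ does not compress to the outside of $V$.
Since $w \neq 0$, every meridian disc of $V$ meets $K$.
This gives the next fact.

\begin{fact}
\label{Fac:Incompressible}
The torus $\bdy V$ is incompressible in $S^3 - K$.
\end{fact}

\section{From diagrams to triangulations}
\label{Sec:Diagrams}

Suppose that $K$ is a non-trivial knot.
Fix a diagram of $K$, on the two-sphere, with $n = c(K)$ crossings.
This has no nugatory crossings.
So its underlying graph is the one-skeleton of a regular cell structure on $S^2$, with $n$ vertices and $2n$ edges.
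Let $\Sigma$ be the barycentric subdivision of this cell structure.
It is a simplicial complex with $8n$ triangles.
The vertices of each triangle are the centre $u$ of a face, the midpoint $v$ of an edge, and a crossing $x$.

We write $y_i$ for the point $(y, i)$ of $S^2 \times [0,1]$.
Divide the prism over the triangle $uvx$ into the three tetrahedra
\[
u_0 v_0 x_0 x_1, \qquad u_0 v_0 v_1 x_1, \qquad u_0 u_1 v_1 x_1.
\]
These fit together to triangulate $S^2 \times [0,1]$.
Cone each boundary component to a point, called a \emph{pole}.
The result is a simplicial triangulation $\calT$ of $S^3$, with $40n$ tetrahedra and $80n$ faces.

We realise $K$ in the one-skeleton of $\calT$ as follows.
For each half-edge $vx$ of the diagram, we take the edge $v_0 x_1$ if it belongs to the overstrand at $x$, and the edge $v_0 x_0$ otherwise.

The complement of the poles is a copy of $S^2 \times \mathbb{R}$.
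It projects to $S^2$, vertically on the prisms and radially from the poles on the cones.
This projection sends a straight arc in a tetrahedron to a straight arc, or a point, in a triangle of $\Sigma$.
Five tetrahedra lie over each triangle.

\begin{lemma}
\label{Lem:Polygon}
Suppose that $K'$ is a knot, disjoint from the one-skeleton of $\calT$, that is made of $s$ straight arcs.
Suppose that the interior of each arc lies in the interior of a tetrahedron, and that no tetrahedron contains more than $48$ of the arcs.
Then $c(K') \leq 120s$.
\end{lemma}

\begin{proof}
Perturb the corners of $K'$ generically, keeping those that lie in faces of $\calT$ within those faces.
The projection of $K'$ is now a diagram.
Two arcs cross at most once, and only if they lie over the same triangle of $\Sigma$.
At most $5 \cdot 48 = 240$ arcs lie over any triangle.
So there are at most $240s/2$ crossings.
\end{proof}

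\section{Normal tori}
\label{Sec:Normal}

In this section and the next, $K$ has winding number $w \geq 1$ in a knotted solid torus $V$.
We position $K$ in the triangulation $\calT$ of Section~\ref{Sec:Diagrams}, carrying $V$ along with it.
We set $T = \bdy V$.

Recall that a closed surface is \emph{normal} if it meets each tetrahedron in a disjoint union of normal triangles and squares.
At most five types of normal disc then occur in any tetrahedron.

\begin{lemma}
\label{Lem:Normal}
After an isotopy of $V$ fixing $K$, the torus $T$ is normal.
\end{lemma}

\begin{proof}
We apply the usual normalisation procedure; see~\cite[Section~3.3]{Matveev}.
Each step either replaces a disc of $T$ by a disc missing the one-skeleton, or pushes $T$ across a subarc of an edge that meets $T$.
Since $K$ is a union of edges disjoint from $T$, every step avoids $K$.
The manifold $S^3 - K$ is irreducible, and $T$ is incompressible in it by Fact~\ref{Fac:Incompressible}.
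So every step is realised by an isotopy in $S^3 - K$.
\end{proof}

From now on $T$ is normal.
We have no bound on its number of normal discs.

\begin{definition}
The torus $T$ cuts the tetrahedra, faces, and edges of $\calT$ into pieces.
Those pieces that lie in $V$ are called \emph{chambers}, \emph{regions}, and \emph{segments}, respectively.
The \emph{sides} of a region are the segments in its boundary.
A region is a \emph{rectangle} if it lies between two parallel normal arcs.
A chamber is \emph{parallel} if it lies between two parallel normal discs.
All other regions and chambers are \emph{exceptional}.
\end{definition}

An exceptional region is either a triangle at a corner of a face, with two sides, or the central region of a face, with at most three sides.
The regions in the boundary of a parallel chamber are all rectangles.
We thus have the following.

\begin{fact}
\label{Fac:Pieces}
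\leavevmode
\begin{enumerate}
\item Each tetrahedron contains at most six exceptional chambers.
\item Each face contains at most four exceptional regions, and these have at most nine sides in total.
\item Each rectangle has exactly two sides.
\item Both chambers adjacent to an exceptional region are exceptional.
\item Any chamber or region that contains a vertex of $\calT$ is exceptional.
\end{enumerate}
\end{fact}

We next give the exceptional pieces a standard shape.

\begin{lemma}
\label{Lem:Medial}
After an isotopy of $T$ preserving each simplex, we may mark a point in the interior of each exceptional region so that the following holds.
Any two marked points on the boundary of an exceptional chamber are joined, through the interior of that chamber, by an embedded path made of at most eight straight arcs.
\end{lemma}

\begin{proof}
Each type of normal disc has a flat representative whose corners are midpoints of edges.
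We call this the \emph{medial disc} of that type.
Isotope $T$ so that every normal disc lies very close to its medial disc.
The rectangles and the parallel chambers are then very thin.

The arcs joining the midpoints of the edges of a face cut it into four small triangles.
Each exceptional region contains the centre of at least one small triangle.
We mark one such centre.

Now fix a tetrahedron.
Take its four medial triangles and one medial square, the latter being of the type used by $T$ if there is one.
These cut the tetrahedron into six convex cells: four small tetrahedra and two pyramids.
The pyramids are adjacent to each other, and each is adjacent to two of the small tetrahedra.
So the adjacency graph of the cells is a tree in which every path has at most four vertices.

Away from a thin neighbourhood of the medial discs that $T$ uses, an exceptional chamber is a union of cells, glued along medial discs that $T$ does not use.
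Given two marked points on its boundary, follow the path in the tree between their cells.
Pass from cell to cell through the centres of the unused medial discs.
Within each cell, use two straight arcs meeting at its centroid.
\end{proof}

\section{Parallelity bundles}
\label{Sec:Parallelity}

We begin with some notation.
Suppose that $G$ is a finite graph.
A \emph{cycle} is an integral one-cycle, so that $H_1(G)$ is the group of cycles.
The \emph{length} $|z|$ of a one-chain $z$ is the sum of the absolute values of its coefficients.
A \emph{circuit} is an embedded oriented closed path.
Every cycle $z$ is a sum of circuits whose lengths add up to $|z|$.

The goal of this section is the following.

\begin{proposition}
\label{Prop:Graph}
Suppose that $K$ has winding number $w \geq 1$ in a knotted solid torus $V$.
Set $n = c(K)$.
Then there is a graph $G$, with at most $320n$ edges, and a homomorphism $\phi \colon H_1(G) \to \ZZ$ with the following properties.
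\begin{enumerate}
\item
There is a cycle $\kappa$ with $|\kappa| \leq 160n$ and $\phi(\kappa) = w$.
\item
The kernel of $\phi$ is generated by cycles $r_1, \dots, r_m$ with $\sum |r_i| \leq 720n$.
\item
The image of $\phi$ contains $2$.
\item
For each circuit $\gamma$, there is a knot in $V$ with winding number $|\phi(\gamma)|$ and with crossing number at most $1000|\gamma|$.
\end{enumerate}
\end{proposition}

The chambers, regions, and segments thicken to the zero-, one-, and two-handles of a handle structure on $V$.
The three-handles come from the vertices of $\calT$ that lie in $V$.
Let $P \subset V$ be the corresponding two-complex.
It has a vertex for each chamber, an edge for each region, and a two-cell for each segment.
The boundary of a two-cell runs once over each region having that segment as a side.
Inclusion induces an isomorphism $H_1(P) \cong H_1(V)$.
We orient $K$ and identify this group with $\ZZ$, so that $[K] = w$.

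\begin{definition}
The \emph{exceptional graph} $G \subset P$ has the exceptional chambers as its vertices and the exceptional regions as its edges.
The homomorphism $\phi \colon H_1(G) \to H_1(V) = \ZZ$ is induced by inclusion.
\end{definition}

By Fact~\ref{Fac:Pieces}, this is indeed a subgraph of $P$, and it has at most $4 \cdot 80n = 320n$ edges.
It need not be connected.

Every edge of $P$ outside of $G$ is a rectangle, and so meets exactly two two-cells.
This is the form in which we use the parallelity bundle.
Unlike~\cite{Lackenby:Satellite, LackenbySchleimer}, we never need to simplify the bundle or to determine its topology.

\begin{definition}
Declare the two sides of each rectangle to be equivalent.
The classes of the resulting equivalence relation on segments are called \emph{sheets}.
A two-chain $y$ in $P$, with coefficients in $\ZZ$ or in $\ZZ/w\ZZ$, is \emph{balanced} if $\bdy y$ has coefficient zero on every rectangle.
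\end{definition}

A rectangle with sides $s$ and $s'$ imposes on a balanced chain an equation $y(s) = \pm y(s')$.
Call a sheet \emph{orientable} if the product of these signs around every closed loop of its rectangles is positive.
The next fact is then immediate.

\begin{fact}
\label{Fac:Sheets}
An orientable sheet $S$ supports a balanced integral chain $[S]$ with coefficient $\pm 1$ on each of its segments.
The restriction of any balanced chain to $S$ is a multiple of $[S]$.
On a non-orientable sheet, any balanced chain $y$ satisfies $2y = 0$.
\end{fact}

\begin{proof}[Proof of Proposition~\ref{Prop:Graph}]
We verify the four properties in turn.

(1)
For each edge $e$ of $K$, choose a tetrahedron $\Delta_e$ that contains it.
Since $e$ misses $T$, it lies in a single chamber of $\Delta_e$.
Suppose that $e$ and $e'$ are consecutive edges of $K$, meeting at the vertex $v$.
Join $\Delta_e$ to $\Delta_{e'}$ by a sequence of distinct tetrahedra, in which consecutive terms share a face containing $v$.
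The chambers and regions of this sequence that contain $v$ are exceptional.
So they form a path in $G$, from the chamber containing $e$ to the chamber containing $e'$.

These paths concatenate to give a closed path.
The path associated with $v$ can be contracted towards $v$ within its chambers.
So the closed path is homotopic to $K$ in $V$.
Let $\kappa$ be the cycle that it carries.
Each tetrahedron is used at most once for each of its four vertices.
Thus $|\kappa| \leq 4 \cdot 40n = 160n$.

(2)
For each orientable sheet $S$, set $r_S = \bdy [S]$.
As $[S]$ is balanced, $r_S$ is a cycle in $G$.
It bounds in $P$, so $\phi(r_S) = 0$.
Each side of each exceptional region contributes at most one to the sum of the lengths $|r_S|$.
By Fact~\ref{Fac:Pieces}, this sum is at most $9 \cdot 80n = 720n$.

Suppose that $z$ is a cycle in $G$ with $\phi(z) = 0$.
Then $z = \bdy y$ for some integral two-chain $y$ in $P$, and $y$ is balanced.
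By Fact~\ref{Fac:Sheets}, the chain $y$ is an integral combination of the $[S]$.
So $z$ is an integral combination of the $r_S$.

(3)
Let $z$ be a cycle in $P$ representing $1 \in H_1(V)$.
Then $wz - \kappa = \bdy y$ for some integral two-chain $y$.
Since $\kappa$ lies in $G$, the reduction of $y$ modulo $w$ is balanced.
By Fact~\ref{Fac:Sheets}, we may write
\[
2y = \sum_S c_S [S] + w y',
\]
where the sum is over orientable sheets, the $c_S$ are integers, and $y'$ is an integral chain.
Taking boundaries gives
\[
w (2z - \bdy y') = 2\kappa + \sum_S c_S r_S.
\]
The right-hand side is supported in $G$.
So $2z - \bdy y'$ is a cycle in $G$, and it represents $2 \in H_1(V)$.

(4)
A circuit $\gamma$ passes through distinct exceptional chambers and distinct exceptional regions.
Join the marked points of consecutive regions by the paths of Lemma~\ref{Lem:Medial}.
This gives a knot $K'$ in the interior of $V$.
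Chambers and regions are contractible, so $K'$ is homotopic to $\gamma$ in $V$.
It is made of at most $8|\gamma|$ straight arcs, with at most $6 \cdot 8 = 48$ in each tetrahedron.
Lemma~\ref{Lem:Polygon} gives $c(K') \leq 960|\gamma|$.
\end{proof}

\section{Short circuits}
\label{Sec:Circuits}

There is no three-dimensional topology in this section.
In the following statement the scale $R$ is arbitrary.
What matters is that the constant $B$ does not depend on it.

\begin{proposition}
\label{Prop:Short}
Suppose that $A \geq 3$ and $R \geq 1$ are integers, and set $B = (2A)^{A^2}$.
Suppose that $G$ is a finite graph with at most $AR$ edges.
Suppose that $\phi \colon H_1(G) \to \ZZ$ is a homomorphism whose image contains $2$, and whose kernel is generated by cycles $r_1, \dots, r_m$ with $\sum |r_i| \leq AR$.
Suppose that $\kappa$ is a cycle with $|\kappa| \leq AR$ and $|\phi(\kappa)| > B$.
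Then there is a circuit $\gamma$ such that
\[
|\gamma| \leq 15R
\qquad \text{and} \qquad
\frac{|\phi(\gamma)|}{|\gamma|} \geq \frac{|\phi(\kappa)|}{BR}.
\]
\end{proposition}

We retain these hypotheses for the rest of the section.
Let $\rho$ be the maximum of $R|\phi(\gamma)|/|\gamma|$ over all circuits $\gamma$ of length at most $15R$.
If there are no such circuits, set $\rho = 0$.
It suffices to prove that $|\phi(\kappa)| \leq B\rho$.
Decomposing a cycle into circuits gives the following.

\begin{fact}
\label{Fac:Density}
If $z$ is a cycle with $|z| \leq 15R$, then $|\phi(z)| \leq \rho|z|/R$.
\end{fact}

Give each edge of $G$ length one, and regard vertices in different components as being infinitely far apart.
Choose a maximal set of vertices whose pairwise distances are greater than $2R$.
We call these \emph{centres}.
For each vertex $v$, choose a centre $\bar{v}$ within distance $2R$ of $v$.

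\begin{definition}
The \emph{coarse graph} $\widehat{G}$ has the centres as its vertices.
Distinct centres $x$ and $y$ are joined by an edge if their distance in $G$ is at most $5R$.
We write $[x,y] = -[y,x]$ for this oriented edge, and we set $[x,x] = 0$.
A \emph{triangle} is a cycle $[x,y] + [y,z] + [z,x]$, where $x$, $y$, and $z$ are distinct and pairwise adjacent.
\end{definition}

\begin{lemma}
\label{Lem:Coarse}
The coarse graph has at most $A^2/2$ edges.
\end{lemma}

\begin{proof}
Suppose that a centre $x$ is not isolated in $\widehat{G}$.
Then its component of $G$ contains a vertex at distance greater than $2R$ from $x$.
So there is a geodesic of length $R$ starting at $x$.
The geodesics obtained from distinct centres are disjoint.
Hence at most $A$ centres are not isolated.
\end{proof}

We define two linear maps on one-chains:
\[
f \colon C_1(G) \to C_1(\widehat{G})
\qquad \text{and} \qquad
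h \colon C_1(\widehat{G}) \to C_1(G).
\]
The map $f$ sends an edge from $u$ to $v$ to $[\bar{u}, \bar{v}]$.
This is defined because $4R + 1 \leq 5R$.
The map $h$ sends the edge $[x,y]$ to a chosen geodesic from $x$ to $y$.
Both maps send cycles to cycles.
For any triangle $\tau$ we have $|h(\tau)| \leq 15R$.
So Fact~\ref{Fac:Density} gives $|\phi(h(\tau))| \leq 15\rho$.

The cycle $f(z)$ may be as long as $z$.
The next lemma replaces it by a much shorter one.

\begin{lemma}
\label{Lem:Approximate}
Suppose that $z$ is a cycle in $G$.
Then there is a cycle $\hat{z}$ in $\widehat{G}$ such that
\begin{enumerate}
\item $|\hat{z}| \leq 2|z|/R$,
\item $f(z) - \hat{z}$ is an integral combination of triangles, and
\item $|\phi(z) - \phi(h(\hat{z}))| \leq 20\rho|z|/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $z$ is a sum of circuits of total length $|z|$, we may assume that $z$ is a circuit.

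We first consider any path $p$, of length at most $R$, with vertices $u_0, \dots, u_k$.
The centres $\bar{u}_i$ are pairwise within distance $5R$.
So each chain
\[
[\bar{u}_0, \bar{u}_{i-1}] + [\bar{u}_{i-1}, \bar{u}_i] - [\bar{u}_0, \bar{u}_i]
\]
is defined, and is either zero or a triangle.
Summing over $i$, we find that $f(p) - [\bar{u}_0, \bar{u}_k]$ is a sum of triangles.

Suppose that $|z| \leq R$.
We take $\hat{z} = 0$.
Then (1) is clear, (2) follows from the previous paragraph, and (3) follows from Fact~\ref{Fac:Density}.

Suppose instead that $|z| > R$.
Divide $z$ into paths $p_1, \dots, p_k$ of length at most $R$, where $k = \lceil |z|/R \rceil \leq 2|z|/R$.
Say that $p_i$ runs from $v_{i-1}$ to $v_i$, with $v_k = v_0$.
We take
\[
\hat{z} = \sum_{i=1}^k [\bar{v}_{i-1}, \bar{v}_i].
\]
Then (1) holds, and (2) follows by applying the second paragraph to each $p_i$.
Let $q_i$ be a geodesic from $v_i$ to $\bar{v}_i$, with $q_k = q_0$.
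Then
\[
z - h(\hat{z}) = \sum_{i=1}^k \big( p_i + q_i - h[\bar{v}_{i-1}, \bar{v}_i] - q_{i-1} \big).
\]
Each summand is a cycle of length at most $R + 2R + 5R + 2R = 10R$.
By Fact~\ref{Fac:Density}, we have $|\phi(z - h(\hat{z}))| \leq 10\rho k$.
This gives (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Short}]
Apply Lemma~\ref{Lem:Approximate} to obtain cycles $\hat{\kappa}$ and $\hat{r}_1, \dots, \hat{r}_m$.
Let $\calR$ consist of the $\hat{r}_i$ together with all of the triangles.
The cycle $\hat{\kappa}$, and every member of $\calR$, has length at most $2A$.
Since $\phi(r_i) = 0$, we also have
\[
|\phi(h(x))| \leq 20A\rho \quad \text{for all $x \in \calR$},
\qquad \text{and} \qquad
|\phi(\kappa) - \phi(h(\hat{\kappa}))| \leq 20A\rho.
\]

Let $D \leq A^2/2$ be the number of edges of $\widehat{G}$.
We regard one-chains in $\widehat{G}$ as row vectors in $\ZZ^D$.
Choose $x_1, \dots, x_s \in \calR$ forming a basis for the rational span of $\calR$.
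So $s \leq D$.
Consider the matrix with rows $x_1, \dots, x_s, \hat{\kappa}$.
By Hadamard's inequality, each of its minors has absolute value at most $H = (2A)^D$.
There are two cases.

\begin{case}
The cycle $\hat{\kappa}$ does not lie in the rational span of $\calR$.
\end{case}

Choose $s+1$ columns for which the corresponding minor is non-zero.
For $y \in \ZZ^D$, let $\theta(y)$ be the determinant formed from these columns and the rows $x_1, \dots, x_s, y$.
Then $\theta \colon \ZZ^D \to \ZZ$ is a homomorphism that vanishes on $\calR$.
It satisfies $0 < |\theta(\hat{\kappa})| \leq H$.

Since $\theta$ vanishes on triangles, Lemma~\ref{Lem:Approximate} gives
\[
\theta(f(r_i)) = \theta(\hat{r}_i) = 0
\qquad \text{and} \qquad
\theta(f(\kappa)) = \theta(\hat{\kappa}) \neq 0.
\]
So $\theta \circ f$ is a non-zero, integer-valued homomorphism on $H_1(G)$ that vanishes on the kernel of $\phi$.
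It therefore equals $\lambda\phi$, for some non-zero rational number $\lambda$.
As $\phi$ takes the value $2$, the number $2\lambda$ is an integer.
Hence
\[
|\phi(\kappa)| = |\theta(\hat{\kappa})| / |\lambda| \leq 2H \leq B.
\]
This is contrary to hypothesis, so this case does not occur.

\begin{case}
The cycle $\hat{\kappa}$ lies in the rational span of $\calR$.
\end{case}

Write $\hat{\kappa} = \sum \lambda_j x_j$.
By Cramer's rule, each $\lambda_j$ is, up to sign, a ratio of two minors, and the denominator is a non-zero integer.
So $|\lambda_j| \leq H$.
We deduce that
\[
|\phi(\kappa)|
\leq 20A\rho + \sum_{j=1}^s |\lambda_j| \, |\phi(h(x_j))|
\leq 20A(1 + DH)\rho
\leq 20A^3 H \rho.
\]
Since $A \geq 3$, we have $20A^3H \leq (2A)^{4 + A^2/2} \leq B$.
Thus $|\phi(\kappa)| \leq B\rho$.
In particular $\rho$ is positive, and a circuit that realises it is the required $\gamma$.
\end{proof}

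\section{Finding a smaller satellite}
\label{Sec:Proofs}

We now combine Propositions~\ref{Prop:Graph} and~\ref{Prop:Short}.
Recall that $W = 10^{2 \cdot 10^{16}}$.

\begin{againShorten}
Suppose that $V$ is a knotted solid torus in $S^3$.
Suppose that $K \subset V$ is a knot with winding number $w > W$.
Then there is a knot $K' \subset V$, with winding number $w' \geq 1$, such that
\[
c(K') \leq \frac{c(K)}{2}
\qquad \text{and} \qquad
\frac{w'}{c(K')} \geq \frac{1}{W} \cdot \frac{w}{c(K)}.
\]
\end{againShorten}

\begin{proof}
Set $n = c(K)$.
Let $G$, $\phi$, $\kappa$, and $r_1, \dots, r_m$ be given by Proposition~\ref{Prop:Graph}.
Set
\[
R = \lfloor n/30000 \rfloor
\qquad \text{and} \qquad
A = 5 \cdot 10^7.
\]
By Fact~\ref{Fac:Genus}, we have $n > 30000$.
So $R \geq 1$ and $n \leq 60000R$.
Hence $720n \leq AR$.
Also $(2A)^{A^2} = W$, which is less than $\phi(\kappa) = w$.

Thus Proposition~\ref{Prop:Short} applies.
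It gives a circuit $\gamma$ with $|\gamma| \leq 15R$ and $|\phi(\gamma)|/|\gamma| \geq w/(WR)$.
By Proposition~\ref{Prop:Graph}(4), there is a knot $K' \subset V$ with winding number $w' = |\phi(\gamma)| \geq 1$ and with
\[
c(K') \leq 1000|\gamma| \leq 15000R \leq n/2.
\]
Note that $c(K')$ is positive, again by Fact~\ref{Fac:Genus}.
Finally,
\[
\frac{w'}{c(K')} \geq \frac{|\phi(\gamma)|}{1000|\gamma|} \geq \frac{w}{1000WR} \geq \frac{w}{Wn}. \qedhere
\]
\end{proof}

The power law follows by repeated shortening.

\begin{againPower}
Suppose that $K$ is a satellite knot with companion $J$ and winding number $w$.
Then
\[
c(K) \geq \frac{w^{a}}{2 \cdot 10^{13}} \, c(J), \qquad \text{where } a = 10^{-17}.
\]
\end{againPower}

\begin{proof}
There is nothing to prove when $w = 0$.
Fix the knotted solid torus $V$ with core $J$, and set $\mu = c(J)/(2 \cdot 10^{13})$.
We show that $c(K) \geq \mu w^a$ for every knot $K \subset V$ with winding number $w \geq 1$, cores included.
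We use induction on $c(K)$.
Note that $\log_2(2W) < 10^{17}$, and so $(2W)^a < 2$.

Suppose that $w \leq W$.
Then $w^a < 2$.
Theorem~\ref{Thm:Lackenby}, and the remark following it, give $c(K) \geq 2\mu > \mu w^a$.

Suppose instead that $w > W$.
Let $K'$ and $w'$ be given by Theorem~\ref{Thm:Shorten}, and set $x = c(K')/c(K)$.
Then $0 < x \leq 1/2$ and $w' \geq xw/W$.
The inductive hypothesis applies to $K'$.
Therefore
\[
c(K) = \frac{c(K')}{x}
\geq \frac{\mu}{x} \left( \frac{xw}{W} \right)^{a}
\geq \frac{2^{1-a}}{W^a} \, \mu w^a
= \frac{2}{(2W)^a} \, \mu w^a
> \mu w^a. \qedhere
\]
\end{proof}

\begin{againKirby}
There is a universal constant $w_0$ with the following property.
Suppose that $K$ is a satellite knot with companion $J$ and winding number at least $w_0$.
Then $c(K) > c(J)$.
\end{againKirby}

\begin{proof}
Take $w_0 = 10^{10^{19}}$.
Then $w_0^a = 10^{100}$, which exceeds $2 \cdot 10^{13}$.
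Now apply Theorem~\ref{Thm:Power}.
\end{proof}

\end{document}
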